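# Nondegenerate Kazantsev–Kraichnan flows are almost surely fast dynamos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the induction equation on the three-torus, driven by a homogeneous incompressible Gaussian velocity field that is white in time. We prove that every sufficiently regular field of this kind whose spectrum is bounded below by a power law is almost surely a fast dynamo. As the resistivity tends to zero, every nonzero magnetic field grows at an exponential rate of at least $\lambda/2-o(1)$, where $\lambda>0$ is the top Lagrangian Lyapunov exponent. No helicity, scale separation or algebraic structure is assumed. The result extends to a class of $C^\infty$ fields.

## 1. Introduction

On $\mathbb T^3=\mathbb R^3/2\pi\mathbb Z^3$, let $W(t,x)=\sum_l\sigma_l(x)W^l_t$. The $W^l$ are independent Brownian motions, the $\sigma_l$ are real divergence-free Fourier modes, and

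$$\mathbb E[W(t,x)\otimes W(s,x')]=(t\wedge s)\sum_{k\in\mathbb Z^3\setminus\{0\}}q(k)e^{ik\cdot(x-x')}.$$

Thus $q(k)$ is a nonnegative Hermitian matrix with $q(k)k=0$ and $q(-k)=\overline{q(k)}$. Put $\mathcal L_uv=u\cdot\nabla v-v\cdot\nabla u$. The Kazantsev–Kraichnan model [Ka, Kr] is the stochastic induction equation

$$dB+\sum_l\mathcal L_{\sigma_l}B\circ dW^l=\kappa\Delta B\,dt,\qquad \operatorname{div}B=0.\tag{1}$$

Let $\lambda$ be the top Lyapunov exponent of the stochastic flow generated by $W$, and let $\Pi_k$ be the orthogonal projection onto $k^\perp$.

**Theorem 1.** *Assume that*

* **(H1)** $\sum_k|k|^{12}\operatorname{tr}q(k)<\infty$;
* **(H2)** $q(k)\ge c|k|^{-p}\Pi_k$ *for some $c,p>0$ and all $k\neq0$.*

*Then $\lambda>0$, and for every $\epsilon>0$ there is $\kappa_0>0$ with the following property. For every $\kappa\in(0,\kappa_0]$ and every nonzero divergence-free $B_0\in L^2$, almost surely*

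$$\liminf_{t\to\infty}\frac1t\log\|B_t\|_{H^{-s}}\ \ge\ \frac\lambda2-\epsilon\qquad\text{for all }s\ge0.$$

Condition (H2) allows any finite degree of smoothness. It can be weakened to allow $C^\infty$ fields.

**Theorem 2.** *There is an unbounded increasing function $\omega$ such that Theorem 1 holds with (H2) replaced by $q(k)\ge c|k|^{-\omega(\log|k|)}\Pi_k$.*

In particular, every smooth homogeneous noise becomes a fast dynamo after adding an arbitrarily small multiple of one fixed independent $C^\infty$ noise.

When $q$ is real there is no $\alpha$-effect, and the mean field $\mathbb EB_t$ solves a heat equation. The theorems show that almost every realization nevertheless grows, even in arbitrarily weak Sobolev norms.

### Previous results

*Growth in the mean.* Growth of moments in this model goes back to Kazantsev [Ka]; see also Baxendale–Rozovskii [BR]. Moments can be dominated by rare realizations, so their growth does not imply almost sure growth.

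Butori and Luongo [BL] derived mean-field equations as scaling limits of (1), with eddy diffusivity smaller than $\kappa$. For helical anisotropic noise they proved mean-square growth, and pathwise growth with high probability on bounded time intervals.

*Linear flows.* Zeldovich, Ruzmaikin, Molchanov and Sokoloff [ZRMS] obtained almost sure growth of the total energy for random linear velocity fields on $\mathbb R^3$. There, stretched field lines never return to cancel one another.

*Constructed fast dynamos.* After Lipschitz examples [CSV1, N], Coti Zelati, Sorella and Villringer [CSV2] proved the fast dynamo conjecture. They constructed a $C^k$-open set of smooth autonomous fast dynamos on $\mathbb T^3$.

Rowan [R] constructed a smooth random fast dynamo from three randomly translated shears, using an exact tridiagonal structure in Fourier space. He raised the problem of showing that random flows satisfying only a nondegeneracy condition are fast dynamos. Results of that generality are known for scalar mixing [BBP, GY].

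Theorems 1 and 2 give such a result for homogeneous Gaussian flows that are white in time, with an explicit rate. To my knowledge, no flow of this type was previously known to be an almost sure fast dynamo.

As in [R], the exceptional null set may depend on $\kappa$; here it may also depend on $B_0$. We do not treat noises with finitely many modes, and we do not claim that $\lambda/2$ is the exact rate.

### Idea of the proof

In time $T$, a small flux loop is stretched into about $e^{\lambda T}$ strands of comparable flux. If the strands had independent signs, the net flux would be about $e^{\lambda T/2}$. The task is to exclude further cancellation.

We take $T$ to be a large multiple of $\log(1/\kappa)$. At a bounded number of times, we give independent random kicks to the cubes of a fine grid. The kicks are too small to change the law of $W$ appreciably, but much larger than the resistive length $\sqrt\kappa$.

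A mixed finite difference in the kicks isolates one strand. The Lyapunov spectrum is $(\lambda,0,-\lambda)$, so displacements in the neutral direction persist, and this finite difference cannot vanish. This is where three dimensions are used. The Kolmogorov–Rogozin inequality, applied along the tree of strands, then gives the square-root lower bound (Section 3).

Two further kicks extract a small loop from an arbitrary field (Section 4). A stopping-time argument passes to infinite time (Section 5).

The expansion over itineraries is familiar from quantum chaos [AN]. The counting in Lemma 8 is that of Ruelle's entropy inequality, and the decoupling in Section 4 follows [CTV].

## 2. A uniform statement and standard tools

Write $L=\log(1/\kappa)$ and $\|v\|_s=\|(1-\Delta)^{s/2}v\|_{L^2}$. All magnetic fields are divergence-free. The symbol $C_0$ denotes *absolute* constants, which may change from line to line.

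**Theorem 3.** *For each integer $M\ge100$ there is $\kappa_M>0$ such that the following holds. Let $\kappa\le\kappa_M$ and suppose that*

$$\begin{gathered}\sum_k|k|^{12}\operatorname{tr}q(k)\le M,\qquad q(k)\ge M^{-1}\Pi_k\ \text{ for }0<|k|\le2,\\ q(k)\ge M^{-1}|k|^{-M(1+L^{-1}\log|k|)}\,\Pi_k\ \text{ for all }k\ne0.\end{gathered}\tag{2}$$

*Then the conclusion of Theorem 1 holds for this $\kappa$, with $\epsilon=C_0/M$.*

*Proof of Theorems 1 and 2.* Under (H1) and (H2), condition (2) holds for all large $M$. This gives Theorem 1.

For Theorem 2, decrease the $\kappa_M$ so that the numbers $L_M=\log(1/\kappa_M)$, preceded by $L_{99}=0$, have increasing gaps. Let $\omega$ be piecewise linear with $\omega(L_M)=M-98$. It is concave. For $L\in[L_M,L_{M+1}]$ we have $\omega(L)\le M$, and hence $\omega(x)\le M(1+x/L)$ for all $x\geq0$. So for small $\kappa$, condition (2) holds with this $M$, and $M\to\infty$ as $\kappa\to0$. ∎

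From now on $M$ is fixed, (2) holds, and $\kappa$ is small. Constants $c,C$ may depend on $M$. "With high probability" (w.h.p.) means with probability $1-o(1)$ as $\kappa\to0$, uniformly in $q$ and in the initial field. Set

$$\tau=\lfloor L/(10M^3)\rfloor,\qquad n=10M^5,\qquad T=n\tau\in[M^2L/2,\ M^2L].$$

Note that $n$ does not depend on $\kappa$.

We will add to the velocity a divergence-free, mean-zero drift $U$, piecewise constant in time, with $\|U_t\|_{C^6}\le1$. Let $S^U_{s,t}$ be the solution operator of (1) with $\mathcal L_UB\,dt$ added to the left side. We write $S^U_t=S^U_{0,t}$ and omit $U$ when it vanishes. Random drifts are always independent of $W$.

We use four standard facts.

**(F1) Energy estimates** [RL, CFH]. Let $m\in\{0,1,2\}$ and $v\in H^m$. Then $v_t=S_t^Uv$ is continuous in $H^m$ and locally square integrable in $H^{m+1}$. It belongs to $H^2$ for $t>0$, and

$$d\|v_t\|_m^2=\big(-2\kappa\|v_t\|_{m+1}^2+O(\|v_t\|_m^2)\big)dt+dN_t,$$

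where $N$ is a local martingale with $d[N]_t\le C\|v_t\|_m^4\,dt$. The constants are independent of $\kappa$. The reason is that the symmetric part of $\mathcal L_{\sigma_l}$ in $H^m$, and its commutator with $\mathcal L_{\sigma_l}$, both have order zero.

For $t\le1$ it follows that

$$\mathbb E\|S_t^Uv\|_m^2\le C\|v\|_m^2,\qquad \mathbb E\|S^U_tv-v\|_{m-1}^2\le C\sqrt t\,\|v\|_m^2.\tag{3}$$

For the second bound, estimate the Itô equation in $H^{m-2}$ and interpolate.

Now let $U=0$ and $0\ne v\in H^2$. Put

$$K(v)=\|v\|_2/\|v\|_1,\qquad K_t=K(v_t),\qquad Y_t=\log\|v_t\|_1.$$

Itô's formula and the inequality $\|v\|_3/\|v\|_2\ge K(v)$ give

$$Y_t=Y_0-\kappa\int_0^tK_s^2\,ds+X_t,\qquad \log K_t-\log K_s\le X'_t-X'_s\quad(s\le t).\tag{4}$$

Here $X,X'$ are Itô processes whose drift and diffusion coefficients are bounded by $C$. These relations hold until $v_t$ first vanishes, and they show that it never does.

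Let $\operatorname{osc}[s,t]$ be the sum of the oscillations of $X$ and $X'$ on $[s,t]$. On unit intervals, each exponential moment of this quantity is uniformly bounded.

**(F2) Flux freezing** [Ku, E]. Let $\phi_t$ be the volume-preserving flow of

$$dZ=\sum_l\sigma_l(Z)\,dW^l+U_t(Z)\,dt+\sqrt{2\kappa}\,d\beta,\tag{5}$$

where $\beta$ is an independent Brownian motion in $\mathbb R^3$. Then $S_t^Uv=\mathbb E_\beta[(\phi_t)_*v]$. Hence, if $v=\operatorname{curl}a\in L^2$ with $a\in L^1$, and $\psi\in C^2$,

$$\langle S_t^Uv,\psi\rangle=\int a(x)\cdot\mathbb E_\beta\big[D\phi_t(x)^{-1}(\operatorname{curl}\psi)(\phi_t(x))\big]\,dx.\tag{6}$$

Homogeneity and incompressibility give $\sum_l\sigma_l\cdot\nabla\sigma_l=0$ and $\sum_l(\nabla\sigma_l)^2=0$. So there is no Itô correction in (5), or in the equation for $A$ below.

**(F3) Cameron–Martin and Pinsker.** Put $\|u\|_q^2=\sum_k\hat u(k)^*q(k)^{-1}\hat u(k)$. The laws of $S_t^Uv$ and $S_tv$ are within total variation distance $\big(\int_0^t\|U_s\|_q^2\,ds\big)^{1/2}$.

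**(F4) Kolmogorov–Rogozin** [P, Ch. III]. Put $\mathcal Q(\xi;\ell)=\sup_x\mathbb P(x\le\xi\le x+\ell)$. For independent real variables $\xi_i$ and $0<\ell_i\le\ell$,

$$\mathcal Q\Big(\sum_i\xi_i;\ell\Big)\le C_0\,\ell\,\Big(\sum_i\ell_i^2\big(1-\mathcal Q(\xi_i;\ell_i)\big)\Big)^{-1/2}.$$

Adding an independent variable does not increase $\mathcal Q$. Also, $\mathcal Q(\xi;\ell)^2\le\mathbb P(|\xi-\xi'|\le\ell)$ for an independent copy $\xi'$.

### The Jacobian along a path

For a continuous adapted path $Z$, define

$$G_t=\sum_l\int_0^t\nabla\sigma_l(Z_s)\,dW^l_s,\qquad dA=dG\,A,\qquad A_0=\mathrm{Id}.$$

By homogeneity and Lévy's theorem, $G$ is a Brownian motion in $\mathfrak{sl}_3(\mathbb R)$ whose law does not depend on $Z$. Thus $\lambda=\lim t^{-1}\log\|A_t\|$. Put $\Lambda=\operatorname{diag}(e^\lambda,1,e^{-\lambda})$.

**Lemma 4.** *We have $c\le\lambda\le M$. Fix $\eta>0$. Uniformly in the unit vector $\mathbf e$, w.h.p. there are matrices $P_0,\dots,P_T$, depending only on $A$, such that*

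$$A_i=P_i\Lambda^iP_0^{-1},\qquad\|P_i^{\pm1}\|\le\kappa^{-\eta},\qquad|A_T^{-\top}\mathbf e|\ge\kappa^\eta e^{\lambda T}.\tag{7}$$

*Proof.* The bound $\mathbb E|A_tv|^2\le e^{Mt}|v|^2$ gives $\lambda\le M$. The matrices $b\otimes k$ with $b\perp k$ and $|k|\le2$ span $\mathfrak{sl}_3$. So the covariance of $G_1$ lies in a compact set of positive definite forms, and $A_1$ has full support in $SL_3(\mathbb R)$.

The matrix $A_t$ is a limit of products of exponentials of i.i.d. symmetric increments. Hence $A_t^{-1}$ has the same law as $A_t$.

Let $N_t$ be either $A_t$ or $A_t^{-\top}$. Furstenberg's theorems [BQ, Ch. 4] give $\lambda>0$ and

$$t^{-1}\mathbb E\log\|N_t\|\to\lambda,\qquad t^{-1}\min_{|v|=1}\mathbb E\log|N_tv|\to\lambda.$$

Both expressions are continuous in the covariance. Along $t=2^j$ the first decreases and the second increases. By Dini's theorem applied to their difference, the convergence along this sequence is uniform. In particular $\lambda$ is continuous in the covariance, so $\lambda\ge c$.

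Fix $\eta'>0$ and put $E=e^{\eta'T}$. Cut time into blocks of a fixed large length $2^j$. Apply Doob's $L^2$ inequality to the centered logarithms of the norms of the block matrices, and to the conditionally centered increments of $\log|N_t\mathbf e|$. This gives, w.h.p.,

$$\|(A_{i'}A_i^{-1})^{\pm1}\|\le Ee^{\lambda(i'-i)}\quad(0\le i\le i'\le T),\qquad|A_T\mathbf e|,\ |A_T^{-\top}\mathbf e|\ge e^{\lambda T}/E.$$

Let $P_0=(v_1,v_2,v_3)\in SO(3)$ consist of right singular vectors of $A_T$, in decreasing order of singular value. Then $|A_Tv_3|$ and $|A_T^{-\top}v_1|$ are at most $Ee^{-\lambda T}$. Therefore

$$|A_iv_1|,\ |A_i^{-\top}v_3|\le Ee^{\lambda i},\qquad|A_iv_3|,\ |A_i^{-\top}v_1|\le E^2e^{-\lambda i}.$$

Also $|A_iv_2|=|A_i^{-\top}v_3\times A_i^{-\top}v_1|\le E^3$. So $P_i=A_iP_0\Lambda^{-i}$ has determinant one and columns of length at most $E^3$. Taking $\eta'$ small proves (7). ∎

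## 3. Amplification of a small flux loop

A **seed** is a field $v=\operatorname{curl}a\in L^2$ with $a=\nu\,\mathbf e+a'$, where

* $\mathbf e$ is a unit vector;
* $\nu$ is a probability density supported in a ball of radius $\sqrt\kappa$;
* $\|a'\|_{L^1}\le\kappa^3$.

**Proposition 5.** *For every seed $v$, w.h.p. $\|S_Tv\|_{-6}\ge\kappa^6e^{\lambda T/2}$.*

The proof occupies this section. We use the scales

$$r=\frac{2\pi}{\lceil2\pi\kappa^{-1/M^2}\rceil},\qquad h=r^4,\qquad\rho=\kappa^{1/4},\qquad\delta=\rho r^{1/2},\qquad\Theta=\kappa^{-\eta}.$$

We write $X\lesssim Y$ for $X\le\Theta^CY$, with $C$ independent of $\eta$. Only finitely many such $C$ occur. We fix $\eta>0$ so small that each $\Theta^{Cn}$ is at most $\min(r^{-1/100},e^{\lambda T/2})$. Note that

$$e^{\lambda\tau}\le r^{-1/10},\qquad\rho\le r^{100},\qquad\sqrt\kappa\le\rho r,\qquad T\le\Theta.$$

### 3.1. Kicks and particles

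Partition $\mathbb T^3$ into cubes $Q$ of side $r$ and center $x_Q$. Choose the grid so that one cube is concentric with the ball supporting $\nu$.

Let $\chi_Q$ be a smooth cutoff with $|\nabla^m\chi_Q|\le C_m(\Theta/r)^m$. It vanishes outside $Q$ and within $r/\Theta$ of $\partial Q$. It equals one at points of $Q$ at distance at least $2r/\Theta$ from $\partial Q$; we call this set the *core* of $Q$. For $|y|\le1$ put

$$p_{Q,y}=\tfrac\rho2\operatorname{curl}\big(\chi_Q(x)\,y\times(x-x_Q)\big).$$

This field equals $\rho y$ on the core, and $|\nabla^mp_{Q,y}|\le C_m\rho\,\Theta(\Theta/r)^m$.

Let $t_j=(j-1)\tau$. Let $y=(y_{j,Q})$, for $1\le j\le n$, be independent and uniform in the unit ball. We call $(y_{j,Q})_Q$ the $j$-th *layer*. Define

$$V_t=h^{-1}\sum_Qp_{Q,y_{j,Q}}\quad\text{for }t\in[t_j,t_j+h],$$

and $V_t=0$ at other times.

Let $U$ be the Fourier truncation of $V$ to $|k|\le r^{-2}$. The derivative bounds give $\|U_t-V_t\|_{C^6}=O(\kappa^\infty)$ and $\|U_t\|_{C^6}\le\kappa^{1/5}$. Here $O(\kappa^\infty)$ means $O(\kappa^N)$ for every $N$. By (2),

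$$\int_0^T\|U_t\|_q^2\,dt\le CT\kappa^{2/5-6/M}\to0.$$

By (F3), it suffices to prove Proposition 5 for $S_T^Uv$.

A **particle** with kicks $y$ is a solution $Z$ of (5) with the drift modified as follows. If $Z_{t_j}\in Q_j$, the drift during $[t_j,t_j+h]$ is $h^{-1}p_{Q_j,y_{j,Q_j}}$. At other times the drift is zero. A particle therefore feels only one variable from each layer.

The **word** of the particle is $(Q_1,\dots,Q_n)$. Its Jacobian $J_t$ solves the linearized equation with the cubes $Q_j$ frozen, and $J_0=\mathrm{Id}$.

For an integer $i$, put $p_i=p_{Q_j,y_{j,Q_j}}$ if $i=t_j$, and $p_i=0$ otherwise. Let $f_i$ be the flow map of $W$ alone over $[i,i+1]$. A particle is **tame** if, for all $0\le i<T$,

$$\begin{aligned}&\|Df_i\|_{C^1}\le\Theta,&&|Z_{i+1}-f_i(Z_i)-Df_i(Z_i)p_i(Z_i)|\le\Theta^3\rho r,\\&\sup_{t\le h}|Z_{i+t}-Z_i|\le r^{3/2},\quad&&\|J_{i+1}J_i^{-1}-Df_i(Z_i)\|\le r.\end{aligned}\tag{8}$$

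**Lemma 6.** *Uniformly in the starting point and in $y$, a particle is tame with probability $1-O(\kappa^\infty)$. Also $\mathbb E\|J_T^{-1}\|^4\le\kappa^{-C}$.*

*Proof.* The last bound follows from Gronwall's inequality, because $T\le CL$. The variable $\|Df_i\|_{C^1}$ has bounded moments of every order [Ku, Ch. 4].

Condition on time $i$ and relabel it as time $0$. Write $x=Z_0$ and $p=p_i$. Let $Z^0$ be the trajectory of $W$ alone from $x$, with Jacobian $A^0$. The Burkholder–Davis–Gundy and Gronwall inequalities give the following bounds in every $L^N(\mathbb P)$, for $t\le1$:

$$\sup_{s\le h}|Z_s-x|=O(r^2),\qquad Z_t-Z_t^0=O(\Theta\rho),\qquad J_t-A^0_t=O(\Theta^2\rho/r).$$

Put $R_t=Z_t-Z^0_t-\min(t/h,1)A_t^0p(x)$. Then

$$dR=\sum_l\big(\nabla\sigma_l(Z^0)R+\epsilon_l\big)dW^l+h^{-1}\mathbf 1_{t\le h}\big(p(Z_t)-A^0_tp(x)\big)dt+\sqrt{2\kappa}\,d\beta,$$

with $\sum_l|\epsilon_l|^2\le C|Z-Z^0|^4$. Hence, in every $L^N(\mathbb P)$,

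$$R_1=O\big(\Theta^2\rho^2+\Theta^2\rho\sqrt h/r+\sqrt\kappa\big)=O(\Theta^2\rho r).$$

Each threshold in (8) exceeds the corresponding moment bound by a positive power of $1/\kappa$. Markov's inequality and a union bound finish the proof. ∎

Let $w$ be a word of length $|w|\le n$, and let $b$ be a continuous vector field. Define

$$F_w(y;b)=\int\mathbb E_\beta\big[\mathbf 1_{\{\text{word begins with }w\}}\ a(x)\cdot J_T^{-1}b(Z_T)\big]\,dx,$$

$$\mu(w)=\int\nu(x)\,\mathbb P_\beta(\text{word begins with }w)\,dx.$$

In both formulas the particle starts at $x$ and has kicks $y$. We refer to $\nu(x)dx\otimes\mathbb P_\beta$ as *mass*.

Let $\psi$ be an independent centered Gaussian vector field with covariance $(1-\Delta)^{-6}$. Then $\mathbb E\|\psi\|_{C^2}^2<\infty$. A bounded linear functional of $\psi\in C^2$ is Gaussian, and its standard deviation is its norm as a functional on $H^6$.

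A tame particle never meets the support of another cube's kick field while that field acts. It therefore follows the flow (5) with drift $V$. Replacing $V$ by $U$ changes this flow and its inverse Jacobian by $e^{CT}O(\kappa^\infty)$ in $L^4(\mathbb P)$, by Gronwall's inequality. So (6) and Lemma 6 give

$$\mathbb E\big|\langle S_T^Uv,\psi\rangle-F_\emptyset(y;\operatorname{curl}\psi)\big|=O(\kappa^\infty).\tag{9}$$

### 3.2. Particles with the same word

The **reference particle** $(x_t)$ has kicks $y$, an independent starting point of density $\nu$, and its own Brownian motion $\beta$. Given $(W,y)$, its word has law $\mu$.

Call the reference particle **good** if three conditions hold:

* it is tame;
* (7) holds along its path;
* each $x_{t_j}$, $1\le j\le n$, is at distance at least $4r/\Theta$ from the boundary of its cube.

The last condition is automatic for $j=1$. For $j\ge2$, the motion during $[t_j-1,t_j]$ is a nondegenerate Brownian motion, so $x_{t_j}$ has bounded density. Hence the reference particle is good w.h.p.

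A good particle stays in the interior of the core during each kick. Its Jacobian is therefore the matrix $A$ of Lemma 4.

**Lemma 7.** *Let $(x_t)$ be good, with word $w=(Q_1,\dots,Q_n)$. Let $(z_t)$ be a tame particle with the same $W$, kicks $\tilde y$ and Jacobian $J$. Put $\zeta_i=P_i^{-1}(z_i-x_i)$, with coordinates $\zeta_i^{(1)},\zeta_i^{(2)},\zeta_i^{(3)}$.*

**(a)** *If $z_{t_j}\in Q_j$, then $|\zeta_i-\Lambda^{i-t_j}\zeta_{t_j}|\le r$ for $t_j\le i\le t_j+\tau$.*

**(b)** *If $z$ has word $w$, then $\|J_T^{-1}-A_T^{-1}\|\le r^{1/2}e^{\lambda T}$.*

**(c)** *If $z$ has word $w$, $z_0\in\operatorname{supp}\nu$ and $|z_T-x_T|\le4\delta$, then*

$$\Big|\zeta_T^{(2)}-\rho\sum_{j=1}^n\big(P_{t_j}^{-1}(\tilde y_{j,Q_j}-y_{j,Q_j})\big)^{(2)}\Big|\lesssim\rho r.$$

*If moreover $\tilde y=y$, then $|\zeta_T^{(3)}|\lesssim\rho r$.*

*Proof.* Let $\tilde p_i$ be the kick fields of $z$. As long as $|z_i-x_i|\le r^{1/2}$, Taylor's formula with (7) and (8) gives

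$$\zeta_{i+1}=\Lambda(\zeta_i+k_i)+\mathcal E_i,\qquad k_i=P_i^{-1}\big(\tilde p_i(z_i)-p_i(x_i)\big),\tag{10}$$

where $|k_i|\lesssim\rho$ and $|\mathcal E_i|\lesssim|\zeta_i|^2+r|\zeta_i|+\rho r$.

(a) We have $|\zeta_{t_j}|\lesssim r$. If the claim holds up to time $i$, then $|\zeta|\lesssim r^{9/10}$ up to that time. By (10), the accumulated error at time $i+1$ is $\lesssim\tau e^{\lambda\tau}r^{9/5}$. It is therefore at most $r$, which closes the induction.

(b) By (a), $|\zeta_i|\lesssim r^{9/10}$ for all $i\le T$. With (8), this gives

$$P_{i+1}^{-1}J_{i+1}J_i^{-1}P_i=\Lambda+O(r^{3/4}).$$

Invert these matrices and multiply them. We obtain

$$\|P_0^{-1}J_T^{-1}P_T-\Lambda^{-T}\|\le e^{\lambda T}\big((1+Cr^{3/4})^T-1\big)\lesssim r^{3/4}e^{\lambda T},$$

which implies (b).

(c) Solve the first coordinate of (10) backward from time $T$, and the other two forward from time $0$. This gives

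$$\max_i|\zeta_i|\le2\Big(|\zeta_0|+|\zeta_T|+\sum_i(|k_i|+|\mathcal E_i|)\Big)\lesssim\rho+r^{9/10}\max_i|\zeta_i|.$$

Hence $\max_i|\zeta_i|\lesssim\rho$, and so $|\mathcal E_i|\lesssim\rho r$. Each $z_{t_j}$ now lies in the core of $Q_j$, which gives

$$k_{t_j}=\rho P_{t_j}^{-1}(\tilde y_{j,Q_j}-y_{j,Q_j}).$$

All other $k_i$ vanish, and $|\zeta_0|\lesssim\sqrt\kappa\le\rho r$. Summing the second and third coordinates of (10) proves (c). ∎

**Lemma 8.** *There is a deterministic $N_*\lesssim e^{\lambda\tau}$ such that, for $0\le j<n$,*

$$\mathbb E\sum_{|w|=j}\sum_Q\mu(wQ)\,\mathbf 1\{\mu(wQ)<\mu(w)/N_*\}=o(1).$$

*Proof.* For $j=0$, one cube has all the mass. Let $j\ge1$ and fix $W$, $y$ and $w$. If some good particle has a word beginning with $w$, choose one and apply Lemma 7(a).

At time $t_{j+1}$, all other such good particles lie in a tube of length $\lesssim e^{\lambda\tau}r$ and radius $\lesssim r$. This tube meets at most $N_1\lesssim e^{\lambda\tau}$ cubes. With $N_*=\Theta N_1$, the expectation is at most $\mathbb P(\text{not good})+1/\Theta$. ∎

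### 3.3. Isolating one strand

Let $y'$ be an independent copy of $y$. For $I\subset\{1,\dots,n\}$, let $y^I$ be obtained from $y$ by replacing the layers in $I$ with those of $y'$. Define

$$D_w(b)=\sum_{I\subset\{1,\dots,|w|\}}(-1)^{|I|}F_w(y^I;b),\qquad D_w=D_w(\operatorname{curl}\psi).$$

**Lemma 9.** *Let $w$ be the word of the reference particle. Then w.h.p.*

$$|D_w|>\kappa^4e^{\lambda T}\mu(w).$$

*Proof.* **Step 1: three further events of high probability.**

(i) For each nonempty $I$,

$$\Big|\sum_{j\in I}\big(P_{t_j}^{-1}(y'_{j,Q_j}-y_{j,Q_j})\big)^{(2)}\Big|\ge\Theta^{-2}.$$

Indeed, $y'$ is independent of $W$, $y$ and the reference particle. On the good event, each row of $P_i^{-1}$ has length at least $1/\Theta$. So the failure probability is $O(1/\Theta)$.

(ii) The tame particles with kicks $y$ and word $w$ that end within $\delta$ of $x_T$ have mass at least $\kappa\mu(w)$.

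To see this, partition $\mathbb T^3$ into $O(\delta^{-3})$ sets of diameter at most $\delta$. Classify tame particles by their word and the set containing their endpoint. The classes whose mass is below $\kappa$ times the mass of their word have total mass $O(\kappa\delta^{-3})=o(1)$.

(iii) For particles with kicks $y^I$, define

$$\pi^I(w)=\int\mathbb E_\beta\Big[\mathbf 1_{\{\text{word}=w\}}\Big(|a'(x)|+(\nu+|a'|)(x)\,\mathbf 1_{\{\text{not tame}\}}\|J_T^{-1}\|\Big)\Big]dx.$$

Then $\pi^I(w)\le\kappa^2\mu(w)$ for every $I$.

Indeed, Lemma 6 gives $\mathbb E\sum_{|w'|=n}\pi^I(w')\le2\kappa^3$. So for each $I$ the failure probability is

$$\mathbb E\sum_{|w'|=n}\mu(w')\mathbf 1\{\pi^I(w')>\kappa^2\mu(w')\}\le2\kappa.$$

Assume from now on that the reference particle is good and that (i)–(iii) hold.

**Step 2: a test field.** Let $g_1$ be the unit vector along the first column of $P_T$. Then $|A_T^{-1}g_1|\lesssim e^{-\lambda T}$. By (7), we can complete $g_1$ to an orthonormal frame $(g_1,g_2,g_3)$ with $\mathbf e\cdot A_T^{-1}g_3\ge e^{\lambda T}/(2\Theta)$. By Lemma 7(b), every tame particle with word $w$ then satisfies

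$$\mathbf e\cdot J_T^{-1}g_3\ge e^{\lambda T}/(4\Theta),\qquad\|J_T^{-1}\|\lesssim e^{\lambda T}.\tag{11}$$

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi\ge0$ and $\chi=1$ on $[-1,1]$. Put $H(s_2,s_3)=s_2\chi(s_2)\chi(s_3)$. In the coordinates $x=x_T+\delta\sum_is_ig_i$, define

$$b=\chi(s_1)\big(\partial_{s_2}H\,g_3-\partial_{s_3}H\,g_2\big).$$

This field is bounded, divergence-free, of mean zero, and supported within $4\delta$ of $x_T$. It equals $\chi(s_1)g_3$ where $|s_2|,|s_3|\le1$.

**Step 3: the contributions to $D_w(b)$.** By (iii) and (11), the contributions of $a'$ and of particles that are not tame are $\lesssim\kappa^2e^{\lambda T}\mu(w)$ in total. It remains to consider tame particles with word $w$ that start in $\operatorname{supp}\nu$ and end in $\operatorname{supp}b$.

If $I\ne\emptyset$, there are no such particles. Indeed, Lemma 7(c) and (i) would give $|\zeta_T|\ge\rho/(2\Theta^2)$. This contradicts $|\zeta_T|\le4\Theta\delta$.

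If $I=\emptyset$, Lemma 7(c) puts each endpoint within $\Theta^C\rho r\le\delta$ of the line $x_T+\mathbb Rg_1$. There $b$ is a nonnegative multiple of $g_3$. By (11), all these contributions are nonnegative. The particles in (ii) end where $b=g_3$. Therefore

$$D_w(b)\ge\Big(\frac\kappa{4\Theta}-\Theta^C\kappa^2\Big)e^{\lambda T}\mu(w)\ge\kappa^{3/2}e^{\lambda T}\mu(w).$$

We can write $b=\operatorname{curl}\varphi$ with $\|\varphi\|_6\le C\delta^{-5}\le\kappa^{-3/2}$. Conditionally on everything except $\psi$, the variable $D_w$ is therefore Gaussian with standard deviation at least $\kappa^3e^{\lambda T}\mu(w)$. The lemma follows. ∎

### 3.4. Summing the strands

*Proof of Proposition 5.* For $0\le j\le n$, put

$$\gamma_j=\kappa^4e^{\lambda T}\big(\Theta\sqrt{N_*}\big)^{j-n},\qquad\theta_j=\mathbb E\sum_{|w|=j}\mu(w)\,\mathbf 1\{|D_w|\le\gamma_j\mu(w)\}.$$

Lemma 9 says that $\theta_n=o(1)$. We show that $\theta_{j+1}=o(1)$ implies $\theta_j=o(1)$.

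Let $\mathcal H$ be generated by $W$, $\psi$, and all layers of $y$ and $y'$ except layer $j+1$. Let $|w|=j$. The masses $\mu(w)$ and $\mu(wQ)$ are $\mathcal H$-measurable, because $Q_{j+1}$ is determined before kick $j+1$. We have

$$D_w=\sum_Q\xi_Q,\qquad\xi_Q=\sum_{I\subset\{1,\dots,j\}}(-1)^{|I|}F_{wQ}(y^I;\operatorname{curl}\psi).$$

Given $\mathcal H$, the variable $\xi_Q$ depends only on $y_{j+1,Q}$. So the $\xi_Q$ are conditionally independent. Moreover $D_{wQ}=\xi_Q-\xi_Q'$, where $\xi'_Q$ is the copy computed from $y'_{j+1,Q}$.

Put $\ell_Q=\gamma_{j+1}\mu(wQ)$. Call the pair $(w,Q)$ *usable* if

$$\mu(wQ)\ge\mu(w)/N_*\qquad\text{and}\qquad\mathbb P\big(|D_{wQ}|\le\ell_Q\mid\mathcal H\big)\le\theta_{j+1}^{1/2}.$$

By Lemma 8 and Markov's inequality, unusable pairs have expected total mass $o(1)$. We may therefore discard the words $w$ whose usable pairs have total mass below $\mu(w)/2$.

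Take a remaining word $w$ of positive mass, and work conditionally on $\mathcal H$. For usable pairs, $\mathcal Q(\xi_Q;\ell_Q)\le\theta_{j+1}^{1/4}\le1/2$. Also

$$\sum_{Q\text{ usable}}\ell_Q^2\ge\frac{\gamma_{j+1}^2\mu(w)^2}{2N_*}.$$

Let $\ell=2\gamma_j\mu(w)$. If some usable pair has $\ell_Q\ge\ell$, then $\mathcal Q(D_w;\ell)\le\theta_{j+1}^{1/4}$. Otherwise (F4) gives

$$\mathcal Q(D_w;\ell)\le C_0\,\gamma_j\sqrt{N_*}/\gamma_{j+1}=C_0/\Theta.$$

Thus $\theta_j=o(1)$.

Since $n$ is fixed, induction gives $\theta_0=o(1)$. So w.h.p.

$$|F_\emptyset(y;\operatorname{curl}\psi)|>\gamma_0\ge\kappa^5e^{\lambda T/2}.$$

On the other hand, $|\langle S_T^Uv,\psi\rangle|\le\kappa^{-1/2}\|S_T^Uv\|_{-6}$ w.h.p., because $\psi$ is an independent Gaussian field. Together with (9), this proves the proposition. ∎

## 4. Arbitrary initial fields

For $0\neq v\in H^2$, put $\Gamma(v)=1+L^{-1}\log K(v)\ge1$.

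**Proposition 10.** *Uniformly in $0\ne v\in H^2$, w.h.p.*

$$\log\frac{\|S_Tv\|_1}{\|v\|_1}\ge\frac{\lambda T}2-C_0M\,\Gamma(v)^2L.$$

*Proof.* Normalize $\|v\|_0=1$. Write $\Gamma=\Gamma(v)$ and $R=K(v)/\kappa=e^{\Gamma L}$. By interpolation, $\|v\|_1\le R$ and $\|v\|_2\le R^2$. Constants depending on $M$ are at most $R$ for small $\kappa$.

**Step 1: two Lie derivatives produce a seed.** After relabelling coordinates, the third component $v^{(3)}$ has $L^2$ norm at least $1/\sqrt3$. Let $\chi$ be a standard smooth bump supported in a ball of radius $\sqrt\kappa$. By averaging over its center, we may assume that

$$\alpha:=\|\chi v^{(3)}\|_0\ge\kappa.$$

Put $f=\chi v^{(3)}/\alpha$, so that $\|f\|_0=1$ and $\|f\|_2\le R^{C_0}$. Let $\chi_N,f_N$ be the Fourier truncations to $|k|\le N$. For a large integer $\xi$, define

$$u_0=\operatorname{curl}\big(\xi^{-2}\chi_N\cos(\xi x_3)\,\mathbf e_2\big),\qquad u_1=\operatorname{curl}\big(\xi^{-1}f_N\sin(\xi x_3)\,\mathbf e_1\big).$$

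Direct differentiation gives

$$\mathcal L_{u_0}v=-\alpha f\cos(\xi x_3)\,\mathbf e_1+\text{error},\qquad u_1=f\cos(\xi x_3)\,\mathbf e_2+\text{error}.$$

Both errors have $L^2$ norm at most $R^{C_0}/N+(RN)^{C_0}/\xi$. Moreover $\int f^2\cos^2(\xi x_3)\,dx=\frac12+O(R^{C_0}/\xi)$.

Take $N$, and then $\xi$, of the size of sufficiently large absolute powers of $R$. For divergence-free fields we have $\mathcal L_ug=\operatorname{curl}(g\times u)$. Hence

$$\mathcal L_{u_1}\mathcal L_{u_0}v=\alpha'\operatorname{curl}(-\nu\,\mathbf e_3+a''),\qquad\alpha'\ge\kappa/3,\qquad\|a''\|_{L^1}\le\kappa^4,\tag{12}$$

where $\nu$ is the probability density proportional to $f^2\cos^2(\xi x_3)$.

The $u_i$ are trigonometric polynomials whose degrees and $C^6$ norms are at most $R^{C_0}$. By (2), we can choose $\varepsilon=\exp(-C_0M\Gamma^2L)$ so that

$$\varepsilon\|u_i\|_{C^6}\le1,\qquad\varepsilon\|u_i\|_q\le1.$$

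**Step 2: realizing the derivatives by kicks.** Let $z_0,z_1,z_0',z_1'$ be independent and uniform in $[0,1]$. Let $h_0$ be a small time, chosen below. For $i=0,1$, define on the interval $[ih_0,(i+1)h_0]$ the difference of solution operators

$$\mathcal D_i=S^{\varepsilon z_iu_i}-S^{\varepsilon z_i'u_i}.$$

By Duhamel's formula, $\mathcal D_i=-\varepsilon h_0(z_i-z_i')\mathcal M_i$, where

$$\mathcal M_i=\frac1{h_0}\int_{ih_0}^{(i+1)h_0}S^{\varepsilon z_iu_i}_{t,(i+1)h_0}\,\mathcal L_{u_i}\,S^{\varepsilon z'_iu_i}_{ih_0,t}\,dt.$$

For $m=1,2$, the estimates (3) give

$$\mathbb E\|\mathcal M_ig\|_{m-1}^2\le R^{C_0}\|g\|_m^2,\qquad\mathbb E\|(\mathcal M_i-\mathcal L_{u_i})g\|_{m-2}^2\le R^{C_0}h_0^{1/2}\|g\|_m^2.$$

Write

$$\mathcal M_1\mathcal M_0v-\mathcal L_{u_1}\mathcal L_{u_0}v=(\mathcal M_1-\mathcal L_{u_1})\mathcal M_0v+\mathcal L_{u_1}(\mathcal M_0-\mathcal L_{u_0})v.$$

The expected squared $H^{-1}$ norm of this field is at most $R^{C_0}h_0^{1/2}$. The field is divergence-free and has mean zero. It is therefore the curl of a field whose $L^1$ norm is controlled by that $H^{-1}$ norm.

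Choose $1/h_0$ to be a sufficiently large absolute power of $R$. Also, $|z_i-z_i'|\ge\kappa$ w.h.p. By (12), w.h.p. $\mathcal D_1\mathcal D_0v$ is a seed multiplied by a scalar of modulus at least $\exp(-C_0M\Gamma^2L)$.

**Step 3: decoupling.** Put

$$\Phi(z_0,z_1)=S_{2h_0,\,2h_0+T}\ S^{\varepsilon z_1u_1}_{h_0,2h_0}\ S^{\varepsilon z_0u_0}_{0,h_0}v.$$

The alternating sum of $\Phi$ over the four points of $\{z_0,z_0'\}\times\{z_1,z_1'\}$ equals $S_{2h_0,2h_0+T}\mathcal D_1\mathcal D_0v$. Apply Proposition 5 conditionally on the $z$ variables and the noise up to time $2h_0$. W.h.p. this sum has $H^1$ norm at least $4\vartheta$, where

$$\vartheta=\exp\big(\lambda T/2-C_0M\Gamma^2L\big).$$

Two applications of Cauchy–Schwarz in the $z$ variables, followed by Jensen's inequality in $W$, give

$$\mathbb P\big(\|\Phi(z_0,z_1)\|_1<\vartheta\big)^4\le\mathbb P\big(\|\Phi\|_1<\vartheta\text{ at all four points}\big)=o(1).$$

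By (F3), removing the two kicks changes the probability by at most $\sqrt{2h_0}$. Hence $\|S_{T+2h_0}v\|_1\ge\vartheta$ w.h.p.

Finally, (4) gives $Y_T\ge Y_{T+2h_0}-L$ w.h.p., and we have $Y_0\le\Gamma L$. This proves the proposition. ∎

## 5. Proof of Theorem 3

First let $0\ne B_0\in H^2$. Use the notation of (4), and put

$$\Gamma_t=\Gamma(B_t),\qquad\mathcal I_t=\kappa\int_0^tK_s^2\,ds.$$

**Step 1: the loss on exceptional events.** Because Proposition 10 holds for every initial field, it also controls how much can be lost when its conclusion fails.

By Proposition 10 and (4), there is $C_1=C_1(M)$ such that, for every initial field,

$$\mathbb P\big(\mathcal I_T<C_1T\,\Gamma_0^2\big)\ge\tfrac12.$$

Define stopping times by $s_0=0$ and

$$s_{j+1}=\inf\big\{t\ge s_j:\ \mathcal I_t-\mathcal I_{s_j}\ge C_1T\,\Gamma_{s_j}^2\big\}.$$

The strong Markov property gives $\mathbb P(s_j\le T)\le2^{-j}$. So $N=\#\{j\ge0:s_j\le T\}$ has bounded moments of every order. By construction and by (4),

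$$\mathcal I_T\le C_1TN\sup_{t\le T}\Gamma_t^2,\qquad\sup_{t\le T}\Gamma_t\le\Gamma_0+\frac{\operatorname{osc}[0,T]}L.$$

Since $T\le M^2L$, Hölder's inequality yields

$$\|\mathcal I_T\|_{L^2(\mathbb P)}+\|Y_T-Y_0\|_{L^2(\mathbb P)}\le CT\,\Gamma_0^2.\tag{13}$$

By Cauchy–Schwarz, the exceptional event in Proposition 10 contributes only $o(1)T\Gamma_0^2$ to $\mathbb E[Y_T-Y_0]$. Since $T\ge M^2L/2$, for small $\kappa$ we obtain

$$\mathbb E[Y_T-Y_0]\ge T\Big(\frac\lambda2-\frac{C_0}M\,\Gamma_0^2\Big).\tag{14}$$

**Step 2: the frequency stays under control.** For $t\in[T-1,T]$, (4) gives $K_T\le K_t\,e^{\operatorname{osc}[T-1,T]}$. Hence

$$\kappa K_T^2\le e^{2\operatorname{osc}[T-1,T]}\,\mathcal I_T.$$

By (13), $\mathbb EK_T^2\le\kappa^{-2}\Gamma_0^2$ for small $\kappa$.

Considering separately $K\le\kappa^{-4}$ and $K>\kappa^{-4}$ shows that $\Gamma^4\le625+\kappa^4K^2$. Therefore

$$\mathbb E\Gamma_T^4\le625+\kappa^2\Gamma_0^2,\qquad\mathbb E\Gamma_T^2\le25+\tfrac12\Gamma_0^2.\tag{15}$$

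**Step 3: iteration.** Fix $\kappa$ small enough for all the preceding estimates. By the Markov property, they hold conditionally on the past on each interval $[jT,(j+1)T]$. In particular, $\mathbb E\Gamma_{jT}^4$ and $\mathbb EK_{jT}^2$ are bounded in $j$.

We now use the strong law for martingale differences bounded in $L^2$. With (15), it gives

$$\limsup_{m\to\infty}\frac1m\sum_{j<m}\Gamma_{jT}^2\le50\qquad\text{a.s.}$$

With (13) and (14), it then gives

$$\liminf_{m\to\infty}\frac{Y_{mT}}{mT}\ge\frac\lambda2-\frac{50\,C_0}M\qquad\text{a.s.}$$

For $t\in[mT,(m+1)T]$, (4) implies

$$Y_t\ge Y_{(m+1)T}-\operatorname{osc}[mT,(m+1)T],\qquad\log K_t\le\log K_{mT}+\operatorname{osc}[mT,(m+1)T].$$

By Borel–Cantelli, these oscillations and $\log K_{mT}$ are almost surely $o(m)$. So the lower bound on $Y_t/t$ holds as $t\to\infty$ through all real times, and $\log K_t=o(t)$.

Log-convexity of Sobolev norms gives

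$$\|B_t\|_{-s}\ge K_t^{-s-1}\|B_t\|_1\qquad(s\ge0).$$

This proves the theorem for $B_0\in H^2$.

For nonzero $B_0\in L^2$, continuity and parabolic smoothing show that almost surely $B_t\in H^2\setminus\{0\}$ for some rational $t>0$. The Markov property completes the proof. ∎

## References

[AN] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[BBP] J. Bedrossian, A. Blumenthal, S. Punshon-Smith, *Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier–Stokes*, Probab. Theory Related Fields 179 (2021).

[BL] F. Butori, E. Luongo, *Mean-field magnetohydrodynamics models as scaling limits of stochastic induction equations*, arXiv preprint, June 2024.

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

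[BR] P. Baxendale, B. Rozovskii, *Kinematic dynamo and intermittence in a turbulent flow*, Geophys. Astrophys. Fluid Dyn. 73 (1993).

[CFH] D. Crisan, F. Flandoli, D. Holm, *Solution properties of a 3D stochastic Euler fluid equation*, J. Nonlinear Sci. 29 (2019).

[CSV1] M. Coti Zelati, M. Sorella, D. Villringer, *A fast dynamo on the three-torus*, arXiv:2603.09861.

[CSV2] M. Coti Zelati, M. Sorella, D. Villringer, *Smooth autonomous fast dynamo action on the three-torus*, arXiv:2609.04153.

[CTV] K. Costello, T. Tao, V. Vu, *Random symmetric matrices are almost surely nonsingular*, Duke Math. J. 135 (2006).

[E] G. Eyink, *Stochastic flux freezing and magnetic dynamo*, Phys. Rev. E 83 (2011), 056405.

[GY] B. Gess, I. Yaroslavtsev, *Stabilization by transport noise and enhanced dissipation in the Kraichnan model*, arXiv:2104.03949.

[Ka] A. P. Kazantsev, *Enhancement of a magnetic field by a conducting fluid*, Sov. Phys. JETP 26 (1968).

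[Kr] R. H. Kraichnan, *Small-scale structure of a scalar field convected by turbulence*, Phys. Fluids 11 (1968).

[Ku] H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press, 1990.

[N] L. Niebel, *A fast dynamo with zero topological entropy*, arXiv:2608.02586.

[P] V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.

[R] K. Rowan, *An AI-discovered smooth random fast dynamo on $\mathbb T^3$*, arXiv:2608.20105.

[RL] B. Rozovsky, S. Lototsky, *Stochastic Evolution Systems*, 2nd ed., Springer, 2018.

[ZRMS] Ya. B. Zeldovich, A. A. Ruzmaikin, S. A. Molchanov, D. D. Sokoloff, *Kinematic dynamo problem in a linear velocity field*, J. Fluid Mech. 144 (1984).
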